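\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\sO}{\mathcal O}
\newcommand{\sK}{\mathcal K}
\newcommand{\sN}{\mathcal N}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sF}{\mathcal F}
\newcommand{\sH}{\mathcal H}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ker}{Ker}
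\DeclareMathOperator{\Coker}{Coker}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1}:}

\begin{document}

\title{Bloch's formula over a Dedekind base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{19E15; 14C15; 14C35}
\keywords{Bloch--Quillen formula; Gersten complex; cycle modules; mixed characteristic}

\begin{abstract}
For regular schemes over a field, Bloch's formula $H^n(X,\sK_n)\cong\CH^n(X)$ is a consequence of Gersten's conjecture. In mixed characteristic that conjecture is open even for discrete valuation rings. We prove Bloch's formula without it, integrally and in every codimension, for smooth schemes over a Dedekind scheme and for all unramified regular schemes. The main point is that the subsheaf of generically trivial classes in $\sK_n$ has a flasque resolution of length at most $n-3$, built from a cycle module on the special fibre. We also deduce that the cohomology of $\sK_n$ is homotopy invariant on these schemes.
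\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a regular noetherian scheme and let $\sK_n$ be the Zariski sheaf associated to Quillen's $K_n$. Bloch's formula is the assertion that $H^n(X,\sK_n)$ is the Chow group $\CH^n(X)$. It goes back to Bloch \cite{Bl74} for $n=2$. Quillen \cite{Qu} proved it for smooth varieties, and Panin's theorem \cite{Pa03} extends it to regular schemes over a field.

The proofs of Quillen and Panin rest on Gersten's conjecture, which says that $\sK_n$ is resolved by the Gersten complex
$$C^p(X,n)=\bigoplus_{x\in X^{(p)}}K_{n-p}(\kappa(x)),\qquad H^n(C^\bullet(X,n))=\CH^n(X).$$
For smooth schemes over a discrete valuation ring (DVR), Gillet and Levine \cite{GL} reduced the conjecture to the local rings at the generic points of the special fibre. For such DVRs it is still open when $n\geq3$, and Bloch's formula over $\Z$ has remained conditional on it. We remove this condition.

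Call a regular noetherian scheme \emph{admissible} if each of its local rings either contains a field or receives a regular local homomorphism from a DVR. (A homomorphism is regular if it is flat with geometrically regular fibres.) Smooth schemes of finite type over a Dedekind scheme are admissible. So are regular noetherian schemes whose local rings of mixed characteristic $(0,p)$ are unramified, that is, satisfy $p\notin\mathfrak m^2$. All cohomology below is Zariski cohomology.

\begin{theorem}[Bloch's formula]\label{main}
Let $X$ be an admissible scheme and let $n\geq0$. Then there is a canonical isomorphism
$$H^n(X,\sK_n)\cong\CH^n(X),$$
and $H^i(X,\sK_n)=0$ for $i>n$. More generally, for every closed subset $Z\subset X$, the natural map
$$H^i_Z(X,\sK_n)\longrightarrow H^i(C^\bullet_Z(X,n))$$
to the cohomology of the Gersten complex with supports in $Z$ is bijective for $i\geq n-1$ and surjective for $i=n-2$.
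\end{theorem}

For smooth schemes over a DVR, the case $n=2$ follows from \cite{Bl86,GL}. Recent results on $K_2$ for other regular schemes are in \cite{KR,Li}. Kato \cite{Ka} treated zero-cycles using Milnor $K$-theory. Skalit \cite{Sk} extended the results of Gillet and Levine to regular morphisms and derived partial analogues of Bloch's formula. We know of no earlier proof that covers all smooth $\Z$-schemes for even one value $n\geq3$. The preprint \cite{Mo} deduces the formula from a claimed proof of Gersten's conjecture for all regular local rings, but counterexamples to that statement have since been given for ramified rings \cite{OA}; see also \cite{Fe} for finite coefficients.

The obstruction to Gersten's conjecture is the sheaf $\sN_n\subset\sK_n$ whose stalk at a local ring $A$ is
$$N_n(A)=\Ker\big(K_n(A)\to K_n(\Frac A)\big).$$
We do not show that it vanishes. Theorem \ref{main} follows from a description of it which bounds its cohomology.

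\begin{theorem}\label{resolution}
Let $V$ be a DVR of mixed characteristic with residue field $k$, and let $n\geq3$. There is a cycle module $M$ over $k$, which is a quotient of Quillen $K$-theory and satisfies $M_m=0$ for $m\leq2$, with the following property. Let $X$ be a smooth $V$-scheme whose special fibre $Y$ is irreducible, with generic point $\eta$. Then $\sN_n$ is supported on $Y$ and has a flasque resolution
$$0\to\sN_n\to i_{\eta*}N_n(\sO_{X,\eta})\to\bigoplus_{y\in Y^{(1)}}i_{y*}M_{n-1}(\kappa(y))\to\cdots\to\bigoplus_{y\in Y^{(n-3)}}i_{y*}M_3(\kappa(y))\to0.$$
\end{theorem}

\noindent The idea is as follows. Gersten's conjecture for a DVR says that its residue maps are surjective. A priori, whether a class on the residue field is a residue depends on the DVR. However, once a residue is multiplied by a symbol $\{a\}$, it becomes a residue for every DVR that we need (Lemma \ref{horizontal}). The reason is that $a$ can be lifted to a unit which is $1$ at all the unwanted places. We show that the classes which lift in this universal sense form a cycle submodule of $K_*$, and $M$ is the quotient.

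The device of a unit that equals $1$ at unwanted places appears in the proofs of local acyclicity by Gillet and Levine \cite{GL}, Geisser \cite{Ge}, L\"uders \cite{Lu}, and Balwe, Hogadi and Pawar \cite{BHP}. The last paper proves acyclicity for cycle modules with surjective residue maps, a hypothesis which for Quillen $K$-theory contains the open case of Gersten's conjecture. Our argument on curves (Lemma \ref{curve}) is modelled on the moving arguments for presheaves with transfers in \cite{Vo}.

Theorem \ref{resolution} also gives homotopy invariance in all degrees, which over a field is due to Sherman \cite{Sh}.

\begin{theorem}\label{homotopy}
Let $X$ be an admissible scheme. Then $H^i(X,\sK_n)\to H^i(\A^1_X,\sK_n)$ is an isomorphism for all $i,n\geq0$.
\end{theorem}

For the improved Milnor $K$-sheaf $\widehat\sK^M_n$ of \cite{Ke} we obtain the following.

\begin{corollary}\label{milnor}
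Let $X$ be smooth of finite type over a Dedekind domain of characteristic zero, and let $n\geq1$. The kernel and cokernel of $H^n(X,\widehat\sK^M_n)\to\CH^n(X)$ are killed by $(n-1)!$.
\end{corollary}

\begin{remark}
The left side of Bloch's formula has products and pull-backs along arbitrary morphisms. Hence Theorem \ref{main} makes $X\mapsto\CH^*(X)$, with integral coefficients, a contravariant functor from admissible schemes to graded rings. We make no claim about ramified regular schemes that are not admissible, and we do not remove the factor $(n-1)!$ in Corollary \ref{milnor}.
\end{remark}

\section{Preliminaries on Gersten complexes over a DVR}

From now on $V$ is a DVR with uniformizer $\pi$, fraction field of characteristic zero and residue field $k$ of positive characteristic. Such a ring is excellent. The field $k$ may be finite or imperfect. A \emph{$k$-field} is a finitely generated extension of $k$.

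Let $O$ be a DVR essentially of finite type over $V$; we allow $\pi=0$ in $O$. We write $\kappa_O$ for its residue field and
$$\partial_O:K_m(\Frac O)\to K_{m-1}(\kappa_O)$$
for the residue map. It is normalized by $\partial_O(\{\varpi\}x)=\bar x$ for $x\in K_*(O)$ and $\varpi$ a uniformizer. Other sign conventions do not affect the cohomology of the Gersten complex. Milnor $K$-theory acts on the Quillen $K$-theory of a field by multiplication. We write $\alpha_{E'}$ for the restriction of a class to a larger field $E'$, and $\Nm$ for norms.

We use the following standard rules (see \cite[\S7]{Qu}, \cite[Chapter V]{We} and \cite[\S\S1--2]{Ro}).
\begin{enumerate}
\item[(K1)] Norms are transitive and satisfy the projection formula. If $E_1/E$ is finite, $E'/E$ is arbitrary and $\alpha\in K_*(E_1)$, then
$$(\Nm_{E_1/E}\alpha)_{E'}=\sum_{\mathfrak p\in\Spec(E_1\otimes_EE')}l_{\mathfrak p}\Nm_{\kappa(\mathfrak p)/E'}(\alpha_{\kappa(\mathfrak p)}),$$
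where $l_{\mathfrak p}$ is the length of the local ring at $\mathfrak p$.
\item[(K2)] If $O\subset O'$ has ramification index one, then $\partial_{O'}(\alpha_{\Frac O'})=(\partial_O\alpha)_{\kappa_{O'}}$.
\item[(K3)] If $F'/\Frac O$ is finite, then $\partial_O\circ\Nm_{F'/\Frac O}=\sum_{O'}\Nm_{\kappa_{O'}/\kappa_O}\circ\partial_{O'}$, where $O'$ runs over the valuation rings of $F'$ above $O$.
\item[(K4)] If $u\in O^\times$, then $\partial_O(\{u\}\alpha)=-\{\bar u\}\partial_O\alpha$. In particular this vanishes if $\bar u=1$.
\item[(K5)] A class in $K_*(\kappa(t))$ with no residue on $\A^1_\kappa$ comes from $K_*(\kappa)$. If $F/\kappa$ is a function field in one variable, then $\sum_v\Nm_{\kappa(v)/\kappa}\circ\partial_v=0$, the sum being over all places of $F/\kappa$.
\end{enumerate}

For a scheme $T$ essentially of finite type over $V$, put $C(T)=\bigoplus_{z\in T}K_*(\kappa(z))$. The Gersten differential $d$ has a component from $z$ to each point $y$ of codimension one in $\overline{\{z\}}$, namely
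\begin{equation}\label{component}
\partial^z_y=\sum_O\Nm_{\kappa_O/\kappa(y)}\circ\partial_O.
\end{equation}
Here $O$ runs over the local rings above $y$ of the normalization of $\overline{\{z\}}$. One has $d\circ d=0$, and $d$ commutes with finite push-forward and smooth pull-back. An element of $C(T)$ is \emph{vertical} if all its components lie in the special fibre, and \emph{horizontal} if they all lie in the generic fibre.

We recall two results on cycle modules.

\begin{theorem}[{Rost \cite[Theorem 6.1, Proposition 8.6]{Ro}}]\label{rost}
Let $M$ be a cycle module over an arbitrary field, and let $Y$ be a localization of a smooth scheme over that field.
\begin{enumerate}
\item If $Y$ is local, then the cycle complex $C^\bullet(Y,M)$ is exact in positive degrees.
\item The pull-back $C^\bullet(Y,M)\to C^\bullet(\A^1_Y,M)$ is a quasi-isomorphism.
\end{enumerate}
\end{theorem}

Quillen $K$-theory is a cycle module over any field \cite[(1.12), (2.5)]{Ro}. Suppose that graded subgroups $\Lambda_*(E)\subset K_*(E)$ are given for all $k$-fields $E$. Suppose that they are stable under restrictions, norms, multiplication by $K^M_*$, and the residue maps of DVRs essentially of finite type over $k$. Then both $\Lambda$ and $K_*/\Lambda$ are cycle modules, since they inherit all the axioms.

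We also use Gersten's conjecture for regular local rings containing a field \cite[\S7, Theorem 5.11]{Qu}, \cite{Pa03}, and the following presentation lemma.

\begin{lemma}[{\cite[Lemma 1]{GL}}]\label{presentation}
Let $X$ be affine and smooth of relative dimension $e$ over $V$. Let $D\subset X$ be a principal effective divisor which is flat over $V$, and let $x\in D$. After replacing $X$ by an affine neighbourhood of $x$, there is a smooth morphism $X\to\A^{e-1}_V$ of relative dimension one whose restriction to $D$ is quasi-finite.
\end{lemma}

The next proposition and its corollary are essentially due to Gillet and Levine; see also \cite{Pa22,DKO}. We include the proof, because we need to keep track of vertical components. It uses Rost's homotopy in the form given in \cite[\S3]{Lu} and \cite[Proposition 3.3]{BHP}.

\begin{proposition}\label{contract}
Let $A$ be the local ring of a smooth $V$-scheme $X$ at a point $x$ of the special fibre. Let $p\geq1$, and let $c\in C^p(A,n)$ be horizontal with $dc$ vertical. Then there is a horizontal $b\in C^{p-1}(A,n)$ such that $c-db$ is vertical. If $dc=0$, we can arrange that $c=db$.
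\end{proposition}

\begin{proof}
We may assume $c\neq0$.

\step{1} The components of $c$ lie at finitely many nonzero primes not containing $\pi$. None of these is contained in the height one prime $\pi A$. Choose $f\notin\pi A$ lying in all of them. After shrinking $X$, we may assume that $X$ is affine and that $D=\{f=0\}$ is a divisor on $X$, flat over $V$. We regard $c$ as an element of $C(D)$. Shrinking again, we may assume that its differential on $D$ has no component outside $\Spec A$. Finally, choose $X\to S=\A^{e-1}_V$ as in Lemma \ref{presentation}.

\step{2} Put $W=D\times_S\Spec A$. The projection $q:W\to D$ is a localization of a smooth relative curve, and $W\to\Spec A$ is quasi-finite. The diagonal embeds $D_A=D\times_X\Spec A$ in $W$ as a Cartier divisor $\Delta$. By Zariski's main theorem, $W$ is open in a finite $A$-scheme $r:\overline W\to\Spec A$.

Since $\Delta$ is finite over $A$, it is closed in $\overline W$. It is therefore a Cartier divisor on $\overline W$, disjoint from $\overline W\setminus W$. As $\overline W$ is semi-local, the ideal of $\Delta$ has a generator $t$, and units lift from closed subschemes of $\overline W$. We may thus assume that $t=1$ on the reduced complement $\overline W\setminus W$.

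\step{3} For $a\in C(D)$, the components of $q^*a$ lie at generic points of fibres of $q$, where $t$ is a unit. We claim that in $C(\overline W)$,
\begin{equation}\label{formula}
d(\{t\}q^*a)=\Delta_*(a|_{D_A})-\{t\}q^*(da).
\end{equation}
At points of $W\setminus\Delta$, this follows from (K4) and $dq^*=q^*d$. At points of $\overline W\setminus W$, both sides vanish by (K4).

It remains to consider points of $\Delta$. Let $z'$ be a generic point of $q^{-1}(z)$. By the dimension formula, the only point of $\Delta$ which can have codimension one in $\overline{\{z'\}}$ is $\Delta(z)$. When $z\in D_A$, this is a rational point of the smooth curve $q^{-1}(z)$, and $t$ is a uniformizer there. So the residue at this point is the component of $a$ at $z$. This proves \eqref{formula}.

Set $H(a)=r_*(\{t\}q^*a)$. Pushing \eqref{formula} forward gives $dH(c)=c-H(dc)$. The operator $H$ preserves horizontal elements and vertical elements. Take $b$ to be the component of $H(c)$ in $C^{p-1}(A,n)$.
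\end{proof}

\begin{corollary}\label{purity}
Let $A$ be as in Proposition \ref{contract}.
\begin{enumerate}
\item The complex $C^\bullet(A[1/\pi],n)$ is a resolution of $K_n(A[1/\pi])$.
\item The transfer identifies $N_n(A)$ with $\Coker\big(K_{n+1}(A[1/\pi])\to K_n(A/\pi)\big)$.
\item The map $N_n(A)\to N_n(A_{(\pi)})$ is injective. In particular $N_n(A)=0$ for $n\leq2$.
\end{enumerate}
\end{corollary}

\begin{proof}
The complex in (1) is the quotient of $C^\bullet(A,n)$ by its vertical elements. By Proposition \ref{contract} it is exact in positive degrees, for every $n$. So the coniveau spectral sequence of $A[1/\pi]$ degenerates, which gives (1). It follows that $N_n(A)$ is the kernel of $K_n(A)\to K_n(A[1/\pi])$, and the localization sequence gives (2).

For (3), let $\eta$ be the point $\pi A$. Suppose that $\alpha\in K_n(A/\pi)$ has image $\alpha_\eta=\partial_\eta\beta$ in $K_n(\kappa(\eta))$, with $\beta\in K_{n+1}(\Frac A)$. Then $d\beta=\alpha_\eta+c$ with $c$ horizontal, and $dc=-d\alpha_\eta=0$. By Proposition \ref{contract}, $c=db$ for some $b\in K_{n+1}(\Frac A)$, so $d(\beta-b)=\alpha_\eta$. By (1), $\beta-b$ lies in $K_{n+1}(A[1/\pi])$. Its boundary is $\alpha$, because $K_n(A/\pi)$ injects into $K_n(\kappa(\eta))$.

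Finally, for $n\leq2$ the group $K_n(\kappa(\eta))$ is generated by symbols, by Matsumoto's theorem. A symbol $\sigma$ equals $\partial_\eta(\{\pi\}\tilde\sigma)$, where $\tilde\sigma$ is a symbol of units lifting it. Hence $N_n(A_{(\pi)})=0$.
\end{proof}

\section{The cycle module of liftable classes}

In this section we fix $n\geq3$ and prove Theorem \ref{resolution}.

\begin{definition}
A \emph{test ring} is the local ring $R$ of a smooth $V$-scheme at a generic point of its special fibre. It is a DVR with uniformizer $\pi$. We put
$$L(R)=\partial_RK_{n+1}(\Frac R)=\Ker\big(K_n(\kappa_R)\to K_n(R)\big),$$
so that $N_n(R)=K_n(\kappa_R)/L(R)$. A \emph{test} for a $k$-field $E$ consists of a test ring $R$ and embeddings of $k$-fields $E\to E'\leftarrow\kappa_R$, with $E'/\kappa_R$ finite.
\end{definition}

If $R$ is a test ring, then so is $R(t)=R[t]_{(\pi)}$. Its residue field is $\kappa_R(t)$.

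\begin{lemma}\label{gauss}
The map $K_m(R)\to K_m(R(t))$ is injective for all $m$. Consequently, a class $c\in K_n(\kappa_R)$ lies in $L(R)$ if $c_{\kappa_R(t)}\in L(R(t))$.
\end{lemma}

\begin{proof}
An element $\xi$ of the kernel dies in $R[t,1/g]$ for some $g$ with nonzero reduction $\bar g$. For every large $s$ there is a monic polynomial of degree $s$ over $\kappa_R$ that is prime to $\bar g$. Let $P\in R[t]$ be a monic lift. Then $g$ is a unit in $R[t]/(P)$, which is free of rank $s$ over $R$. The transfer shows that $s\xi=0$. Using $s$ and $s+1$, we get $\xi=0$. The second assertion follows because the transfer $K_n(\kappa_R)\to K_n(R)$ commutes with flat base change.
\end{proof}

\begin{definition}\label{lambda}
Let $E$ be a $k$-field. For $m\leq n$, let $\Lambda_m(E)$ be the group of all $\alpha\in K_m(E)$ such that
$$\Nm_{E'/\kappa_R}(\sigma\cdot\alpha_{E'})\in L(R)$$
for every test $E\to E'\leftarrow\kappa_R$ and every $\sigma\in K^M_{n-m}(E')$. For $m>n$, let $\Lambda_m(E)$ be the subgroup generated by the elements $\Nm_{E_1/E}(\tau\cdot\alpha)$, where $E_1/E$ is finite, $\tau\in K^M_{m-n}(E_1)$ and $\alpha\in\Lambda_n(E_1)$.
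\end{definition}

\begin{lemma}\label{easy}
The groups $\Lambda_*$ are stable under restrictions, norms and multiplication by $K^M_*$. Moreover $\Lambda_m=K_m$ for $m\leq2$.
\end{lemma}

\begin{proof}
In degrees at most $n$, stability under restriction is clear, because a test for an extension of $E$ is a test for $E$. For norms, (K1) expresses a test applied to $\Nm_{E_1/E}\alpha$ as an integral combination of tests applied to $\alpha$. The definition also gives $\{a\}\Lambda_m\subset\Lambda_{m+1}$ for $m\leq n$. In degrees above $n$, the three stability properties follow from (K1) and the case of degree $n$.

Let $m\leq2$. In Definition \ref{lambda}, the class $\sigma\alpha_{E'}$ is then a sum of symbols. Write $E'/\kappa_R$ as a tower of simple extensions and lift the minimal polynomials to monic polynomials. This gives a DVR $R'$, finite over $R$, with uniformizer $\pi$ and residue field $E'$. Every symbol in $K_n(E')$ is a residue for $R'$. Its norm therefore lies in $L(R)$, by (K3).
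\end{proof}

To study residues, we transport a valuation along a test.

\begin{lemma}\label{slice}
Let $O$ be a DVR essentially of finite type over $V$, with $\pi$ in its maximal ideal. Let $\kappa_O\to E'\leftarrow\kappa_R$ be a test. Then there is a DVR $O'$, essentially of finite type over $O\otimes_VR$, with the following properties.
\begin{enumerate}
\item A uniformizer of $O$ is a uniformizer of $O'$.
\item The residue field of $O'$ is $E'$, compatibly with the given maps from $O$ and $R$.
\item If $\pi\neq0$ in $O$, then $\Frac O'$ is finite over $\Frac R$. If $\pi=0$ in $O$, then $\Frac O'$ is a function field in one variable over $\kappa_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of $O\otimes_VR\to E'$ is a ring between $\kappa_R$ and $E'$, so it is a field $E_1$. Let $B$ be the localization of $O\otimes_VR$ at the kernel. It is essentially smooth over $O$. Hence a uniformizer $\varpi$ of $O$ belongs to a regular system of parameters $\varpi,b_1,\dots,b_s$ of $B$. The ring $B/(b_1,\dots,b_s)$ is a DVR with uniformizer $\varpi$ and residue field $E_1$. Enlarge its residue field to $E'$ by lifting minimal polynomials, as in the previous proof. This gives $O'$ satisfying (1) and (2).

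Put $R_0=R$ if $\pi\neq0$ in $O$, and $R_0=\kappa_R$ otherwise. Then $R_0\to O'$ is injective, local and essentially of finite type, with finite residue field extension. The dimension formula gives
$$\operatorname{trdeg}(\Frac O'/\Frac R_0)=1-\dim R_0,$$
which is (3).
\end{proof}

\begin{lemma}\label{horizontal}
Let $O$ be as in Lemma \ref{slice}, with $\pi\neq0$ in $O$. Then $\partial_OK_n(\Frac O)\subset\Lambda_{n-1}(\kappa_O)$.
\end{lemma}

\begin{proof}
Let $\beta\in K_n(\Frac O)$. Take a test $\kappa_O\to E'\leftarrow\kappa_R$ and an element $a\in E'^\times$. Choose $O'$ as in Lemma \ref{slice} and put $F'=\Frac O'$. Then $O'$ is one of the finitely many valuation rings of $F'$ above $R$. By weak approximation, there is $\tilde a\in F'$ which is a unit in all of them, with residue class $a$ in $O'$ and residue class $1$ in the others. By (K2), (K3) and (K4),
$$\partial_R\Nm_{F'/\Frac R}(\{\tilde a\}\beta_{F'})=-\Nm_{E'/\kappa_R}\big(\{a\}(\partial_O\beta)_{E'}\big).$$
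The left side lies in $L(R)$.
\end{proof}

\begin{corollary}\label{sandwich}
Let $X$, $Y$ and $\eta$ be as in Theorem \ref{resolution}, and put $R=\sO_{X,\eta}$. Then
$$\Lambda_n(\kappa(\eta))\subset L(R)\qquad\text{and}\qquad\partial^\eta_yL(R)\subset\Lambda_{n-1}(\kappa(y))\quad\text{for all }y\in Y^{(1)}.$$
\end{corollary}

\begin{proof}
The first inclusion comes from the test $E'=\kappa_R$. For the second, let $\beta\in K_{n+1}(\Frac R)$. In the two-dimensional local scheme $\Spec\sO_{X,y}$, the only point of codimension one in the special fibre is $\eta$. So $d\circ d=0$ gives
$$\partial^\eta_y\partial_R\beta=-\sum_z\partial^z_y(\partial_z\beta),$$
where $z$ runs over the points of codimension one in the generic fibre of $\Spec\sO_{X,y}$. By \eqref{component}, the right side is a sum of norms of residues of the kind treated in Lemma \ref{horizontal}. It lies in $\Lambda_{n-1}(\kappa(y))$ by Lemma \ref{easy}.
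\end{proof}

We now turn to valuations that are trivial on $k$.

\begin{lemma}\label{curve}
Let $R$ be a test ring, put $\kappa=\kappa_R$, and let $F/\kappa$ be a function field in one variable. For every place $v$ of $F/\kappa$, every $f\in F^\times$ and every $\gamma\in\Lambda_n(F)$, we have
$$\Nm_{\kappa(v)/\kappa}\partial_v(\{f\}\gamma)\in L(R).$$
\end{lemma}

\begin{proof}
Let $\Sigma$ be the finite set of places at which $\gamma$ has a nonzero residue. For a place $x\notin\Sigma$ with uniformizer $\varpi$, put $\gamma(x)=\partial_x(\{\varpi\}\gamma)$. By (K4),
\begin{equation}\label{value}
\partial_x(\{g\}\gamma)=\ord_x(g)\,\gamma(x)\qquad\text{for all }g\in F^\times.
\end{equation}

\step{1} We show that $\Nm_{\kappa(x)/\kappa}\gamma(x)\in L(R)$ for every $x\notin\Sigma$. By Riemann--Roch, for every large $s$ there is $h\in F$ which vanishes on $\Sigma$ and has divisor of poles exactly $s\cdot x$. Identify $\kappa(h)$ with the residue field of $R(t)$. Then $F\xrightarrow{\ \mathrm{id}\ }F\leftarrow\kappa(h)$ is a test, so
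$$\delta=\Nm_{F/\kappa(h)}\gamma\in L(R(t)).$$
By (K3), $\delta$ has no residue away from $h=0$. By (K5) in the coordinate $1/h$, it is the restriction of a class $c\in K_n(\kappa)$. Lemma \ref{gauss} shows that $c\in L(R)$.

On the other hand, $x$ is the only place above $h=\infty$. The projection formula, (K3) and \eqref{value} give
$$c=\partial_\infty(\{1/h\}\delta)=\Nm_{\kappa(x)/\kappa}\partial_x(\{1/h\}\gamma)=s\Nm_{\kappa(x)/\kappa}\gamma(x).$$
The assertion follows by using $s$ and $s+1$.

\step{2} By weak approximation, choose $g\in F^\times$ such that $g/f$ has value $1$ at $v$, and $g$ has value $1$ at every place of $\Sigma\setminus\{v\}$. By (K4), the residue of $\{g\}\gamma$ at $v$ is $\partial_v(\{f\}\gamma)$, and its residues on $\Sigma\setminus\{v\}$ vanish. The reciprocity law (K5) and \eqref{value} now give
$$\Nm_{\kappa(v)/\kappa}\partial_v(\{f\}\gamma)=-\sum_{x\notin\Sigma\cup\{v\}}\ord_x(g)\Nm_{\kappa(x)/\kappa}\gamma(x).$$
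This lies in $L(R)$ by Step 1.
\end{proof}

\begin{proposition}\label{submodule}
The groups $\Lambda_*$ form a cycle submodule of $K_*$ over $k$.
\end{proposition}

\begin{proof}
By Lemma \ref{easy}, only stability under residues remains. Let $O$ be a DVR essentially of finite type over $k$, with fraction field $F$.

\step{1} We show that $\partial_O\beta\in\Lambda_{m-1}(\kappa_O)$ in the following two cases:
\begin{enumerate}
\item[(a)] $m\leq n$ and $\beta\in\Lambda_m(F)$;
\item[(b)] $m=n+1$ and $\beta=\{f\}\alpha$, with $f\in F^\times$ and $\alpha\in\Lambda_n(F)$.
\end{enumerate}
Take a test $\kappa_O\to E'\leftarrow\kappa_R$ and a symbol $\sigma\in K^M_{n+1-m}(E')$, with $\sigma=1$ in case (b). Choose $O'$ as in Lemma \ref{slice}. Then $F'=\Frac O'$ is a function field in one variable over $\kappa_R$, and $O'$ is the ring of a place with residue field $E'$. Lift $\sigma$ to a symbol $\tilde\sigma$ of units of $O'$. By (K2) and (K4),
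$$\sigma\cdot(\partial_O\beta)_{E'}=\pm\partial_{O'}(\tilde\sigma\cdot\beta_{F'}).$$
In both cases $\tilde\sigma\beta_{F'}=\{g\}\gamma$ for some $g\in F'^\times$ and $\gamma\in\Lambda_n(F')$. Indeed, in case (a) we take for $g$ the first entry of $\tilde\sigma$, in case (b) we take $g=f$, and we apply Lemma \ref{easy}. By Lemma \ref{curve}, the norm of $\sigma\cdot(\partial_O\beta)_{E'}$ to $\kappa_R$ lies in $L(R)$, as required.

\step{2} Let $m>n$. By (K3) and stability under norms, it is enough to treat $\beta=\tau\alpha$ with $\tau\in K^M_{m-n}(F)$ and $\alpha\in\Lambda_n(F)$. The group $K^M_{m-n}(F)$ is generated by the symbols $\{u_1,\dots,u_{m-n-1},f\}$ with $u_i\in O^\times$ and $f\in F^\times$. For such a symbol $\tau$,
$$\partial_O(\tau\alpha)=\pm\{\bar u_1,\dots,\bar u_{m-n-1}\}\,\partial_O(\{f\}\alpha).$$
This lies in $\Lambda_{m-1}(\kappa_O)$ by case (b) and Lemma \ref{easy}.
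\end{proof}

\begin{proof}[Proof of Theorem \ref{resolution}]
Put $M=K_*/\Lambda$. By Proposition \ref{submodule} and Lemma \ref{easy}, this is a cycle module with $M_m=0$ for $m\leq2$. The sheaf $\sN_n$ vanishes on the generic fibre by Quillen's theorem.

Let $R=\sO_{X,\eta}$. By Corollary \ref{sandwich}, the first differential of $C^\bullet(Y,M)$ factors as
\begin{equation}\label{factor}
M_n(\kappa(\eta))\twoheadrightarrow K_n(\kappa(\eta))/L(R)=N_n(R)\longrightarrow\bigoplus_{y\in Y^{(1)}}M_{n-1}(\kappa(y)).
\end{equation}
This map and the remaining differentials of $C^\bullet(Y,M)$ define the complex in the theorem. Its terms after $\sN_n$ are flasque, and it stops in codimension $n-3$ because $M_m=0$ for $m\leq2$.

We check exactness at a point $x\in Y$, with $A=\sO_{X,x}$. The map $N_n(A)\to N_n(R)$ is injective by Corollary \ref{purity}(3). Exactness at the terms of positive codimension follows from \eqref{factor} and Theorem \ref{rost}(1) for $M$. The image of $N_n(A)$ in $N_n(R)$ is the image of $K_n(A/\pi)$, so it is killed by the first differential.

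Conversely, suppose that $\alpha\in K_n(\kappa(\eta))$ represents a class killed by that differential. Then $d\alpha$ is a cocycle in $C^1(\Spec A/\pi,\Lambda)$. By Theorem \ref{rost}(1) for $\Lambda$, there is $\lambda\in\Lambda_n(\kappa(\eta))$ with $d\lambda=d\alpha$. By Gersten's conjecture for $A/\pi$, the class $\alpha-\lambda$ comes from $K_n(A/\pi)$. Since $\lambda\in L(R)$, the class of $\alpha$ in $N_n(R)$ comes from $N_n(A)$.
\end{proof}

\section{Bloch's formula}

For a regular noetherian scheme $T$, let $\sC_n$ be the complex of flasque sheaves $U\mapsto C^\bullet(U,n)$. The kernel of the augmentation $\sK_n\to\sC_n^0$ is $\sN_n$. We put $\sN_n=0$ for $n<0$.

\begin{proposition}\label{limit}
Let $T$ be a noetherian scheme with a regular morphism to $\Spec V$.
\begin{enumerate}
\item There are isomorphisms $\sH^0(\sC_n)\cong\sK_n/\sN_n$ and $\sH^1(\sC_n)\cong\sN_{n-1}$, compatible with smooth pull-back. Moreover $\sH^p(\sC_n)=0$ for $p\geq2$.
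\item For every $x\in T$ and every $a\geq n-2$, we have $H^a_x(\Spec\sO_{T,x},\sN_n)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
At points of the generic fibre, both assertions follow from Panin's theorem. Let $A$ be the local ring at a point $x$ of the special fibre. By Popescu's theorem \cite[Tag 07GC]{St}, $A$ is a filtered colimit of rings $A_\lambda$ as in Proposition \ref{contract}.

\step{1} By Quillen's theorem and Corollary \ref{purity}(1), the group $H^a(\Spec A_\lambda[1/\pi],\sK_n)$ is $K_n(A_\lambda[1/\pi])$ for $a=0$ and vanishes for $a>0$. Passing to the limit (\S\ref{continuity}), the same holds for $A$. By Panin's theorem, $C^\bullet(A[1/\pi],n)$ computes this cohomology, so it resolves $K_n(A[1/\pi])$. Also by Panin's theorem, $C^\bullet(A/\pi,n-1)$ resolves $K_{n-1}(A/\pi)$.

The exact sequence of complexes
$$0\to C^\bullet(A/\pi,n-1)[-1]\to C^\bullet(A,n)\to C^\bullet(A[1/\pi],n)\to0$$
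now shows that $C^\bullet(A,n)$ has cohomology only in degrees $0$ and $1$. These two groups are the kernel and cokernel of
$$\partial:K_n(A[1/\pi])\to K_{n-1}(A/\pi).$$
Since the $K$-groups of $A[1/\pi]$ inject into those of $\Frac A$, we also have, for all $m$,
\begin{equation}\label{kernel}
N_m(A)=\Ker\big(K_m(A)\to K_m(A[1/\pi])\big).
\end{equation}
By the localization sequence, $\Ker\partial=K_n(A)/N_n(A)$ and $\Coker\partial=N_{n-1}(A)$. Thus $\sH^1(\sC_n)$ and $\sN_{n-1}$ are quotients of the sheaf $\sK_{n-1}$ of the special fibre by the same subsheaf. This proves (1).

\step{2} The right side of \eqref{kernel} commutes with filtered colimits. Applying this to the localizations of $A$, we see that $\sN_n$ on $\Spec A$ is the colimit of the inverse images of the sheaves $\sN_n$ on $\Spec A_\lambda$. For $n\leq2$ these sheaves vanish, by Corollary \ref{purity}(3).

For $n\geq3$, each of them has a flasque resolution in degrees $0,\dots,n-3$, obtained by localizing the one in Theorem \ref{resolution}. Hence its cohomology with any closed support vanishes in degrees $a\geq n-2$. Lift generators of the maximal ideal of $A$ to some $A_\lambda$, use their zero loci as supports, and pass to the limit. This proves (2).
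\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\sD$ be the cone of $\sK_n\to\sC_n$ on $X$. Let $x\in X$ and put $T=\Spec\sO_{X,x}$. If $\sO_{X,x}$ contains a field, then $\sD|_T$ is acyclic and $\sN_n|_T=0$, by Panin's theorem.

Otherwise $T$ has a regular morphism to the spectrum of a DVR of mixed characteristic. By Proposition \ref{limit}(1), the only cohomology sheaves of $\sD|_T$ are $\sN_n$ in degree $-1$ and $\sN_{n-1}$ in degree $1$. So there is an exact sequence
$$H^{a+1}_x(T,\sN_n)\to H^a_x(T,\sD)\to H^{a-1}_x(T,\sN_{n-1}).$$
For $a\geq n-2$, both outer terms vanish by Proposition \ref{limit}(2).

Lemma \ref{support} now shows that, for every closed $Z\subset X$,
\begin{equation}\label{vanishing}
H^a_Z(X,\sD)=0\quad\text{and}\quad H^a_Z(X,\sN_n)=0\qquad\text{for all }a\geq n-2.
\end{equation}
As the terms of $\sC_n$ are flasque, we have an exact sequence
$$H^{i-1}_Z(X,\sD)\to H^i_Z(X,\sK_n)\to H^i(C^\bullet_Z(X,n))\to H^i_Z(X,\sD).$$
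This gives the last assertion of the theorem. The others follow by taking $Z=X$, because $C^\bullet(X,n)$ vanishes above degree $n$ and its $n$-th cohomology group is $\CH^n(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{milnor}]
Let $\sN^M_n\subset\widehat\sK^M_n$ be the subsheaf of generically trivial classes. L\"uders \cite[Theorem 1.1]{Lu} proved that on a smooth scheme over an excellent DVR, the Milnor Gersten complex resolves $\widehat\sK^M_n/\sN^M_n$. This gives an exact sequence
$$H^n(X,\sN^M_n)\to H^n(X,\widehat\sK^M_n)\to\CH^n(X)\to H^{n+1}(X,\sN^M_n).$$
By \cite[Proposition 10]{Ke}, there are natural maps $\widehat\sK^M_n\to\sK_n\to\widehat\sK^M_n$ whose composite is multiplication by $\pm(n-1)!$. They preserve generic triviality, so multiplication by $(n-1)!$ on $\sN^M_n$ factors through $\sN_n$. By \eqref{vanishing}, it kills the two outer groups.
\end{proof}

\section{Homotopy invariance}

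\begin{proof}[Proof of Theorem \ref{homotopy}]
By the Leray spectral sequence for $\A^1_X\to X$, we may assume that $X=\Spec A$ is local. By Popescu's theorem and \S\ref{continuity}, we may further assume that $A$ is essentially smooth over a field, or is as in Proposition \ref{contract}. The first case follows from Quillen's theorem and Theorem \ref{rost}(2).

In the second case, Proposition \ref{limit}(1) gives distinguished triangles
$$\sN_n\to\sK_n\to\sK_n/\sN_n,\qquad\sK_n/\sN_n\to\sC_n\to\sN_{n-1}[-1]$$
on $X$ and on $\A^1_X$, compatible with pull-back. So it suffices to prove homotopy invariance for $\sC_n$ and for the sheaves $\sN_m$. For $\sC_n$, apply Theorem \ref{rost}(2) to the generic fibre and to the special fibre.

For $\sN_m$ we may assume $m\geq3$. Let $M$ be the cycle module attached to $m$ by Theorem \ref{resolution}. Put $Y=\Spec A/\pi$ and $R=A_{(\pi)}$. By that theorem and \eqref{factor}, $H^a(X,\sN_m)$ is the $a$-th cohomology group of $C^\bullet(Y,M)$ for $a\geq1$. For $a=0$, it is the image of the zeroth cohomology group in $N_m(R)$. Here we use the part of the cycle complex which begins with $M_m$. The same description holds for $\A^1_X$, with $\A^1_Y$ and $R(t)$ in place of $Y$ and $R$.

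Theorem \ref{rost}(2) shows that pull-back is bijective for $a\geq1$ and surjective for $a=0$. It is injective for $a=0$ by Lemma \ref{gauss}.
\end{proof}

\section{Appendix}

We record the two standard facts on Zariski cohomology that were used above.

\subsection{Continuity}\label{continuity}
Let $T=\varprojlim T_\lambda$ be a cofiltered limit of noetherian schemes with affine transition maps. Let $\sF_\lambda$ be a compatible system of abelian sheaves, and let $\sF$ be the colimit of their inverse images on $T$. Then
$$H^a(T,\sF)=\varinjlim H^a(T_\lambda,\sF_\lambda)$$
by \cite[Expos\'e VI, \S8.7]{SGA}. The same holds with supports in the inverse images of a closed subset of some $T_\lambda$, by applying this to the open complements as well. These statements apply to $\sK_n$, because $K$-theory commutes with filtered colimits of rings.

\subsection{Cohomology with supports}

\begin{lemma}\label{support}
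Let $\sF$ be a bounded below complex of abelian sheaves on a noetherian scheme $X$, and fix an integer $a$. Suppose that $H^a_x(\Spec\sO_{X,x},\sF)=0$ for all $x\in X$. Then $H^a_Z(X,\sF)=0$ for all closed $Z\subset X$.
\end{lemma}

\begin{proof}
We use noetherian induction on $Z$. Let $z$ be a generic point of $Z$ and let $\xi\in H^a_Z(X,\sF)$. By continuity,
$$\varinjlim_{U\ni z}H^a_{Z\cap U}(U,\sF)=H^a_z(\Spec\sO_{X,z},\sF)=0.$$
So $\xi$ vanishes on some neighbourhood $U$ of $z$. It therefore comes from $H^a_{Z\setminus U}(X,\sF)$, which is zero by induction.
\end{proof}

\begin{thebibliography}{SGA4}

\bibitem[BHP]{BHP} C. Balwe, A. Hogadi and R. Pawar, \emph{Milnor-Witt cycle modules over an excellent DVR}, arXiv preprint, March 2022.

\bibitem[Bl74]{Bl74} S. Bloch, \emph{$K_2$ and algebraic cycles}, Ann. of Math. 99 (1974), 349--379.

\bibitem[Bl86]{Bl86} S. Bloch, \emph{A note on Gersten's conjecture in the mixed characteristic case}, Contemp. Math. 55 (1986), 75--78.

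\bibitem[DK\O]{DKO} A. Druzhinin, H. Kolderup and P. A. \O stv\ae r, \emph{Cousin complexes in motivic homotopy theory}, arXiv:2402.10541.

\bibitem[Fe]{Fe} N. Feld, \emph{Finite-coefficient Gersten injectivity fails in ramified mixed characteristic}, arXiv:2608.05005.

\bibitem[Ge]{Ge} T. Geisser, \emph{Motivic cohomology over Dedekind rings}, Math. Z. 248 (2004), 773--794.

\bibitem[GL]{GL} H. Gillet and M. Levine, \emph{The relative form of Gersten's conjecture over a discrete valuation ring: the smooth case}, J. Pure Appl. Algebra 46 (1987), 59--71.

\bibitem[Ka]{Ka} K. Kato, \emph{Milnor $K$-theory and the Chow group of zero cycles}, Contemp. Math. 55 (1986), 241--253.

\bibitem[Ke]{Ke} M. Kerz, \emph{Milnor $K$-theory of local rings with finite residue fields}, J. Algebraic Geom. 19 (2010), 173--191.

\bibitem[KR]{KR} A. Krishna and J. Rathore, \emph{Unramified cohomology and Brauer--Manin pairing}, arXiv:2609.09127.

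\bibitem[Li]{Li} Y. Li, \emph{Quillen's local parameter conjecture in dimension four}, arXiv:2610.13469.

\bibitem[L\"u]{Lu} M. L\"uders, \emph{On the relative Gersten conjecture for Milnor $K$-theory in the smooth case}, arXiv:2010.02622.

\bibitem[Mo]{Mo} S. Mochizuki, \emph{Gersten's conjecture}, arXiv:0704.2275.

\bibitem[OA]{OA} OpenAI, \emph{An integral degree-three Gersten counterexample}, preprint, September 2026, github.com/openai/math.

\bibitem[Pa03]{Pa03} I. Panin, \emph{The equicharacteristic case of the Gersten conjecture}, Proc. Steklov Inst. Math. 241 (2003), 154--163.

\bibitem[Pa22]{Pa22} I. Panin, \emph{Moving lemmas in mixed characteristic and applications}, arXiv:2202.00896.

\bibitem[Qu]{Qu} D. Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973, 85--147.

\bibitem[Ro]{Ro} M. Rost, \emph{Chow groups with coefficients}, Doc. Math. 1 (1996), 319--393.

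\bibitem[SGA4]{SGA} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Tome 2, Lecture Notes in Math. 270, Springer, 1972.

\bibitem[Sh]{Sh} C. Sherman, \emph{$K$-cohomology of regular schemes}, Comm. Algebra 7 (1979), 999--1027.

\bibitem[Sk]{Sk} C. Skalit, \emph{Regular morphisms and Gersten's conjecture}, arXiv:1710.00303.

\bibitem[St]{St} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[Vo]{Vo} V. Voevodsky, \emph{Cohomological theory of presheaves with transfers}, Ann. of Math. Stud. 143, Princeton Univ. Press, 2000, 87--137.

\bibitem[We]{We} C. Weibel, \emph{The $K$-book}, Grad. Stud. Math. 145, Amer. Math. Soc., 2013.

\end{thebibliography}

\end{document}
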